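# The left-right action of a discrete subgroup of $\mathrm{SL}(3,\mathbb R)$ on its Stone–Čech boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be any discrete subgroup of $\mathrm{SL}(3,\mathbb R)$. Part of its Stone–Čech boundary fibers over the projective matrices of rank two, and we prove a rigidity theorem for the non-amenable quasi-invariant measures on this space. It follows that a quasi-invariant Radon boundary measure is tempered exactly when it vanishes on the boundaries of the infinite subgroups with non-amenable centralizer. For i.c.c. $\Gamma$ this determines the norm of the left-right representation in the Calkin algebra. In general, $\Gamma$ has the Akemann–Ostrand property if and only if it does not contain $\mathbb Z\times\mathbb F_2$. Hence this property is not invariant under quasi-isometry or measure equivalence.

## 1. Introduction

Akemann and Ostrand [AO] proved that the left-right representation of $\mathbb F_2\times\mathbb F_2$ on $\ell^2(\mathbb F_2)$ becomes tempered, that is, weakly contained in the regular representation, once the compact operators are factored out. A countable group $\Gamma$ has the *Akemann–Ostrand property* if its Calkin representation $\pi_{\mathcal C}:C^*(\Gamma\times\Gamma)\to\mathbb B(\ell^2\Gamma)/\mathbb K(\ell^2\Gamma)$ is tempered. Hyperbolic groups and rank one lattices have this property, and for exact groups it implies solidity ([Sk], [Oz]). An infinite subgroup with non-amenable centralizer is an obstruction [Sk]. The usual proofs show that $\Gamma\times\Gamma$ acts amenably on the Stone–Čech boundary $\partial_\beta\Gamma$. This fails for every lattice in $\mathrm{SL}(3,\mathbb R)$, because it is a measure equivalence invariant [Sa] and some of these lattices contain $\mathbb Z\times\mathbb F_2$.

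The closest earlier work is that of Bassi and Rădulescu [BR]. They show that a quasi-invariant Radon measure on $\partial_\beta\mathrm{SL}(3,\mathbb Z)$ is the sum of a tempered measure and a measure whose coefficients vanish when both variables diverge. Thus $\pi_{\mathcal C}$ factors through an exotic completion $C^*_{c_0'}$. The Akemann–Ostrand property of $\mathrm{SL}(3,\mathbb Z)$ had been announced in the preprint [Ra], which we do not use; the later paper [BR] regards it as open.

We treat all discrete subgroups of $\mathrm{SL}(3,\mathbb R)$, including those for which the property fails. Write $C(c)$ for the centralizer of $c$ in $\Gamma$. For i.c.c. $\Gamma$ and $f\in C^*(\Gamma\times\Gamma)$ we obtain
$$\|\pi_{\mathcal C}(f)\|=\max\Big\{\|f\|_{\rm red},\ \sup_{c}\|\lambda_{(\Gamma\times\Gamma)/\operatorname{diag}C(c)}(f)\|\Big\},\tag{1}$$
where $c$ runs over the elements of infinite order. We also determine which boundary measures are tempered. For $\mathrm{SL}(3,\mathbb Z)$ all of them are, so the second summand in [BR] can be omitted.

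As in [BR], we send a boundary point to a projective matrix and reduce to the case of rank two. Unless the action is amenable, the natural conditional measures on this space are atomic or absolutely continuous. When they are atomic, a blow-up argument shows that the resulting measurable sections are regular. Similar dichotomies are known for stationary measures ([BQ], [BRH]), but here only a measure class is given. We borrow the averaging of entropy over scales from [HS], the passage from product structure to invariance from [EK], and the passage from directional to joint regularity from [Jo].

Section 2 collects analytic tools and Section 3 describes the boundary. Section 4 contains the rigidity theorem, which is applied to $\partial_\beta\Gamma$ in Section 5. The results are assembled in Section 6. We do not determine $\pi_{\mathcal C}$ for discrete subgroups of $\mathrm{SL}(n,\mathbb R)$ with $n\ge4$.

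## 2. Preliminaries

Throughout, $G=\mathrm{SL}(3,\mathbb R)$ and $|g|=\max(\|g\|,\|g^{-1}\|)$. We abbreviate "absolutely continuous with respect to Lebesgue measure" to a.c.

### 2.1 Covariant representations

A *covariant representation* over a $\Lambda$-space $X$ is a unitary representation $\pi$ of $\Lambda$ with a regular spectral measure $\mathsf P$ on $X$ such that $\pi(g)\mathsf P(A)\pi(g)^*=\mathsf P(gA)$. It has *class* $\mu$ if $\mathsf P$ and $\mu$ have the same null sets.

For compact $X$ these are the representations of the full crossed product, so they are all tempered if the irreducible ones are. An irreducible one has class $\mu$ for an ergodic quasi-invariant Radon probability $\mu$: take a weighted sum of the translates of $\nu_\xi=\langle\mathsf P(\cdot)\xi,\xi\rangle$. Applying Cauchy–Schwarz on finite partitions of $X$ gives Herz's majorization
$$|\langle\pi(g)\xi,\xi\rangle|\le\int\sqrt{d\nu_\xi\,d(g\nu_\xi)}.\tag{2}$$

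**Lemma 2.1.** *Let $\Lambda$ be discrete in $G$ or in $G\times G$, and let $\pi$ be covariant of class $\mu$. Then $\pi$ is tempered if either of the following holds.*

1. *There is an equivariant measurable map from $(X,\mu)$ to the probability measures on the full flag manifold of the ambient group.*
2. *A total set of vectors satisfies $\sum_{|g|\le R}|\langle\pi(g)\xi,\xi\rangle|^2=O(R^\varepsilon)$ for every $\varepsilon>0$.*

*Proof.* (1) The action on the flag manifold is topologically amenable [BO, Theorem 5.4.1]. Integration gives approximately equivariant maps $p_n:X\to\operatorname{Prob}(\Lambda)$. The isometries $\xi\mapsto\sum_hp_n(\cdot)(h)^{1/2}\xi\otimes\delta_h$ approximately intertwine $\pi$ with $\pi\otimes\lambda$.

(2) This is the argument of [CHH]. If $f$ is supported in $\{|g|\le R\}$, Cauchy–Schwarz gives $\langle\pi(f^*f)^n\xi,\xi\rangle\le C_\varepsilon R^{n\varepsilon}\|\lambda(f)\|^{2n}$. So the spectral measure of $\pi(f^*f)$ at $\xi$ is carried by $[0,\|\lambda(f)\|^2]$. $\Box$

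### 2.2 Gaussian observations

Let $U$ be a bounded random vector in $\mathbb R^d$ with law $\nu$, and $W$ an independent standard Gaussian vector. For $J=h^Th>0$ put $O=hU+W$. Let $I_\nu(J)$ be the mutual information of $U$ and $O$, and put
$$\Sigma=\operatorname{Cov}(hU\mid O)=\operatorname{Cov}(W\mid O).$$
If $h$ is replaced by $e^{(tH+t'H')/2}h$, with $H,H'$ symmetric and commuting, the gradient and Hessian formulas of [GSV], [PP] read
$$\partial_tI=\tfrac12\mathbb E\operatorname{tr}(H\Sigma),\qquad \partial_t\partial_{t'}I=\tfrac12\mathbb E\operatorname{tr}(HH'\Sigma-H\Sigma H'\Sigma).\tag{3}$$

Let $p$ be the density of $O$. The derivatives of $\log p$ are given by conditional cumulants of $W$, so their moments are bounded independently of $\nu$ and $J$. In particular,
$$\nabla^2\log p=\Sigma-1,\qquad \mathbb E|\nabla\log p|^2=\mathbb E\operatorname{tr}(1-\Sigma).\tag{4}$$

Extend $I_\nu$ homogeneously to finite measures. We use three further properties.

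* **(I1)** $I_\nu$ is increasing in $J$, and $C\|\nu\|$-Lipschitz for the invariant metric on positive matrices. This follows from (3).
* **(I2)** $I_{\nu+\nu'}-I_\nu-I_{\nu'}$ is bounded and increasing in $J$. Indeed, it is the information that $O$ carries about which summand $U$ came from.
* **(I3)** Applying a contraction to $U$ does not increase $I_\nu(1)$ [AL, Theorem 1.5].

### 2.3 Defect measures

Let $u_n$ be bounded and weakly null in $L^2(\mathbb R^d)$, with supports in a fixed compact set. Along an ultrafilter it has a *microlocal defect measure* ([Ge], [Ta]). This is the positive measure $\eta$ on the cosphere bundle such that $\lim\langle Au_n,u_n\rangle=\int a\,d\eta$ for every pseudodifferential operator $A$ of order zero with principal symbol $a$.

The projection of $\eta$ to $\mathbb R^d$ is $\lim|u_n|^2du$. The measure $\eta$ is natural under diffeomorphisms acting on half-densities, and is multiplied by $|\varphi|^2$ when $u_n$ is multiplied by a continuous function $\varphi$. It depends continuously, in total variation, on $(u_n)$ for the seminorm $\lim\|u_n\|_2$.

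## 3. A boundary of projective matrices

Let $M$ be the manifold of projective $3\times3$ matrices of rank two, with the action $(g_1,g_2)m=g_1mg_2^{-1}$. For $m\in M$ put
$$k=\ker m,\qquad \ell=\ker m^T,\qquad S=\mathbb R^3/k.$$
The points $k,\ell\in\mathbb P^2$ transform by $g_2$ and $g_1^{-T}$ respectively. The map $(k,\ell):M\to B=\mathbb P^2\times\mathbb P^2$ has fiber $\mathrm{PGL}(2,\mathbb R)$, and the group acts between fibers by left-right translations.

**Definition 3.1.** An ergodic nonsingular $\Lambda$-space over $M$ satisfies **(N)** if it admits no equivariant measurable family of probability measures on the circles $\mathbb P(S)$. An equivariant vector bundle has *positive weight* if it is a direct sum of bundles $\operatorname{Sym}^jS\otimes L$, with $j\ge1$ and $L$ a line bundle.

The spaces $T_k\mathbb P^2$ and $T_\ell\mathbb P^2$ are of this form with $j=1$, because $m$ identifies $S$ with $\operatorname{ran}m$ up to a scalar. The vertical tangent space of $M\to B$ is of this form with $j=2$.

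**Lemma 3.2.** *Assume (N), and let $E$ have positive weight. Every equivariant family of finite measures on $\mathbb P(E)$ is zero. Every equivariant family of finite measures on $E$ is concentrated at $0$.*

*Proof.* A nonzero element of $\operatorname{Sym}^jS$ has $j$ linear factors in $\mathbb P(S\otimes\mathbb C)$. Each determines a point mass or a harmonic measure on $\mathbb P(S)$. Apply this to the first nonzero component of a vector, integrate and normalize. A family violating the lemma would then contradict (N). $\Box$

Now let $\Gamma<G$ be infinite and discrete. For $\omega\in\partial_\beta\Gamma$, let $(m,m')$ be the projective limit of $(x,x^{-1})$ as $x\to\omega$, as in [BR]. Since $mm'=m'm=0$, the ranks are $(1,1)$, $(2,1)$ or $(1,2)$.

**Lemma 3.3.** *Let $\pi$ be a non-tempered covariant representation of $\Gamma\times\Gamma$ over $\partial_\beta\Gamma$, of ergodic class $\mu$. After possibly applying $x\mapsto x^{-1}$, we have $m\in M$ almost everywhere, and (N) holds.*

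*Proof.* The ranks are almost everywhere constant. Ranks $(1,1)$ give the flags $\operatorname{ran}m\subset\ker m'$ and $\operatorname{ran}m'\subset\ker m$, which Lemma 2.1(1) excludes. Inversion exchanges the other two cases. When $m\in M$, a line in $S$ gives a plane containing $k$ and a line in $\operatorname{ran}m$, hence again a pair of flags. So (N) follows from the same lemma. $\Box$

Call $c\in\Gamma$ *exceptional* if it has infinite order and $C(c)$ is non-amenable. The nontrivial elements of $G$ with non-solvable centralizer are the conjugates of $\operatorname{diag}(t,t,t^{-2})$, $t\ne1$. Thus an exceptional $c$ has centralizer $L_c\simeq\mathrm{GL}(2,\mathbb R)$ in $G$. Let $A_c$ be the intersection of $\Gamma$ with the center of $L_c$. Let $\mathcal O\subset\partial_\beta\Gamma$ be the open set formed by all translates of the sets $\partial_\beta A_c$.

**Lemma 3.4.** *Two distinct sets of the form $gA_ch$, with $g,h\in\Gamma$, have at most one common point. The stabilizer of $A_c$ in $\Gamma\times\Gamma$ is*
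$$\Lambda_c=\{(\gamma a,\gamma):\gamma\in C(c),\ a\in A_c\}.$$
*If a non-amenable subgroup of $\Gamma$ has infinite centralizer, that centralizer is some $A_c$.*

*Proof.* The group $L_c$ is self-normalizing and is the centralizer of each nontrivial element of $A_c$. This gives the first two assertions. Two distinct conjugates of $L_c$ have solvable intersection, since it preserves two lines or two planes. This gives the third. $\Box$

## 4. Measures on $M$

In this section $\Lambda<G\times G$ is countable, and $\mu$ is an ergodic quasi-invariant probability on $M$ satisfying (N). We also write $\mu$ for its images on factors of $M$. Lemma 3.2 applies to these factors by pulling back.

### 4.1 Conditional measures

**Proposition 4.1.** *For each of the three fibrations $M\to B\xrightarrow{\,k\,}\mathbb P^2\to\{\mathrm{pt}\}$, the conditional measures are either almost all atomic or almost all a.c.*

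*Proof.* Denote them by $\mu_y$, and write points of the total space as $z=(y,u)$. The group preserves their measure classes. By ergodicity it suffices to reach a contradiction when almost every $\mu_y$ is singular and has no atoms.

The fibers have dimension $d=2$ or $3$. For $d=3$ we use conformal charts for the bi-invariant Lorentz metric. These exist because, in the coordinates $\left(\begin{smallmatrix}1&a\\b&ab+c^2\end{smallmatrix}\right)$, the metric is proportional to $(dc^2+da\,db)/c^2$. Up to scalars, fiber derivatives then lie in $\mathrm{SL}^\pm(2,\mathbb R)$ or $\mathrm O(2,1)$. The matrices $h^Th$, for $h$ in this group, form a hyperbolic plane $\mathbb H$ whose boundary is identified with $\mathbb P(S)$.

*Step 1: an equivariant convex function.* For a finite measure $\nu\ll\mu$ supported in a compact part of a fiber chart, let $I_\nu$ be the integral over $y$ of $I_{\nu_y}$. Let $\operatorname{Av}$ be an ultralimit of the means $\frac1n\int_0^n ds$, and set
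$$F_\nu(J)=\operatorname{Av}\big[I_\nu(e^sJ)-I_\nu(e^s)\big].$$
By (I2) this is additive in $\nu$. By (I1) we can therefore write $F_\nu(J)=\int F(z,J)\,d\nu(z)$, with $F(z,\cdot)$ Lipschitz. Since $\operatorname{Av}$ is translation invariant, multiplying $J$ by a scalar changes $F(z,J)$ by a term independent of $J$.

Fix $g\in\Lambda$ and $\varepsilon>0$. Cut the space into countably many pieces, on each of which the fiber maps of $g$ differ from a single linear map by $\varepsilon$-Lipschitz maps. Apply (I3), in both directions, and (I1) to measures on these pieces. As $\varepsilon\to0$ we find that
$$F(gz,J)-F(z,Dg^T J\,Dg)$$
is independent of $J$. The same holds for changes of chart. So $F(z,\cdot)|_{\mathbb H}$ is equivariant modulo constants.

Along a geodesic $J_t=h^Te^{tH}h$ of $\mathbb H$, formula (3) gives
$$\partial_t^2I_\nu(e^sJ_t)=\tfrac14\mathbb E\|[H,\Sigma]\|_{HS}^2+\partial_s\big(\tfrac12\mathbb E\operatorname{tr}H^2\Sigma\big).\tag{5}$$
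The last term has mean zero in $s$. Integrating twice in $t$ shows that every $F_\nu$ is convex on $\mathbb H$, and hence so is almost every $F(z,\cdot)$.

If a convex function on $\mathbb H$ has no minimum, the closures of its sublevel sets shrink to one boundary point. If its minimum set is nonempty but has empty interior, that set is a point, a segment, a ray or a geodesic. Each of these cases gives a canonical probability on $\partial\mathbb H$. By (N), almost every $F(z,\cdot)$ is therefore constant on a disc. Choose a set $A$ of positive measure for which the same disc works, and let $\nu$ be $\mu|_A$, normalized.

*Step 2: the covariance is close to $0$ or $1$.* Let $\operatorname{Av}'$ denote averaging over $s$ and over $J$ in a smaller disc. Write $\Sigma=\sigma1+\Sigma^0$ with $\Sigma^0$ traceless. Integrate (5) over short geodesic segments in the disc. The matrices $H$ that occur have scalar commutant, so we get the first identity below. The second follows by averaging $\partial_s^2I_\nu$ in (3):
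$$\operatorname{Av}'\mathbb E\|\Sigma^0\|^2=0,\qquad \operatorname{Av}'\mathbb E[\sigma(1-\sigma)]=0.\tag{6}$$

Put $v=\nabla\log p$. Since $\Sigma-1$ is a Hessian, $(d-1)\nabla\sigma=\operatorname{div}\Sigma^0$. For $0\le\psi\in C_c^\infty(1,\infty)$, integration by parts gives
$$d\,\mathbb E[\psi(\sigma)(\sigma-1)]=-\mathbb E[\psi(\sigma)|v|^2]-\tfrac1{d-1}\mathbb E[\psi'(\sigma)\,v\cdot\operatorname{div}\Sigma^0]\le C_\psi(\mathbb E\|\Sigma^0\|^2)^{1/2}.$$
The inequality uses a second integration by parts and the moment bounds of §2.2. The averaged law of $\sigma$ is thus carried by $[0,1]$. By (6), it is carried by $\{0,1\}$.

*Step 3: the value $0$ does not occur.* Put $r=e^{-s/2}$. Call $s$ an *$L$-gap* at $z=(y,u)$ if
$$\mu_y(B(u,r/L))\ge(1-1/L)\,\mu_y(B(u,Lr)).$$
Let $\theta_{z,s}$ be the law of the direction of $u'-u$, where $u'$ is drawn from $\mu_y$ conditioned on $B(u,r)$. It is defined because there are no atoms. Let $\kappa_L(z)$ be the weak-$*$ mean in $s$ of $\theta_{z,s}$ times the indicator of the $L$-gaps. As $L\to\infty$, these measures decrease to a measure $\kappa(z)$.

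Fix $g$ and $L'$. On small balls around almost every $z$, the map $g$ is almost linear. By Besicovitch's differentiation theorem, its fiberwise Radon–Nikodym derivative is almost constant there in the mean. Hence, for $L$ and $s$ large, an $L$-gap at $z$ is an $L'$-gap at $gz$, and $g\theta_{z,s}$ differs weakly from $\theta_{gz,s}$ by $O(1/L)+o(1)$. So $g\kappa(z)\le\kappa(gz)$, and $\kappa$ is equivariant. By Lemma 3.2 it vanishes. That is, the mean frequency of $L$-gaps tends to zero as $L\to\infty$.

Let $U'$ be a copy of $U$, conditionally independent given $(y,O)$. Then
$$\mathbb E\big[1_{\sigma<\varepsilon}|U-U'|^2\big]=O(\varepsilon r^2).$$
The conditional law of $U'$ is $\nu_y$ times a Gaussian weight. When $|W|\le R$, this weight varies on $B(U,Lr)$ by a factor bounded in terms of $R$ and $L$. Fix $R$ and $L$, and let $\varepsilon$ be small. By Markov's inequality, outside probability $O(\sqrt\varepsilon)$ the conditions $\sigma<\varepsilon$ and $|W|\le R$ force an $L$-gap of $\nu_y$ at $U$. At density points of $A$ and for large $s$, this is an $L/2$-gap of $\mu_y$.

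So the averaged law of $\sigma$ has no atom at $0$. By (4),
$$\operatorname{Av}'\mathbb E|\nabla\log p|^2=0.\tag{7}$$

*Step 4: contradiction with singularity.* Write $\varphi_r=r^{-d}\varphi(\cdot/r)$. By (7) there are $r_n\to0$ and a Gaussian density $\gamma$ such that
$$\int\|\nu_y*\varphi_{r_n}\|_1\,dy\to0\tag{8}$$
for $\varphi=\partial_i\gamma$. The functions $\varphi$ satisfying (8) form a closed ideal of $L^1(\mathbb R^d)$. This ideal contains every $\varphi$ with $\hat\varphi\in C_c^\infty(\mathbb R^d\setminus0)$, and hence every $\varphi$ of integral zero. Call a fibered measure with this property *flat*.

Flatness is preserved by sums, norm limits, and multiplication by bounded functions that are continuous in $u$. It therefore passes to absolutely continuous measures. It is also preserved by fiberwise diffeomorphisms, as one sees by localizing and freezing the derivative. By ergodicity, every finite $\nu'\ll\mu$ with compact support in a chart is flat. The same localization shows that $g(\nu'_y*\varphi_{r_n})$ and $(g\nu'_y)*\varphi_{r_n}$ are asymptotically equal in $L^1$, for any compactly supported probability density $\varphi$.

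The functions $(\nu'_y*\varphi_{r_n})^{1/2}$ are weakly null in $L^2$, because $\nu'_y$ is singular. Form their defect measures, taking the ultralimit weak-$*$ in $y$. By §2.3 the result has the form $\int\eta_z\,d\nu'(z)$, where the probabilities $\eta_z$ on the vertical cospheres do not depend on $\nu'$. They are equivariant by the preceding paragraph. This contradicts Lemma 3.2. $\Box$

### 4.2 Measurable sections

We begin with a Liouville theorem. Let $L^0(V;E)$ be the space of measurable maps $V\to E$ with local convergence in measure. Let $\mathrm{Pol}_D$ be the subspace of polynomials of degree at most $D$.

**Lemma 4.2.** *Let $V$ be a sum of bundles $S\otimes L_i$, and let $E=\operatorname{Sym}^jS\otimes L$. Let $\Pi_z$ be an equivariant family of translation invariant probabilities on $L^0(V_z;E_z)/\mathrm{Pol}_D$. Then almost every $\Pi_z$ is carried by $\mathrm{Pol}_{D+1}/\mathrm{Pol}_D$.*

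*Proof.* Let $\Delta_w$ be the difference operator with step $w$. For $w_i\in V_z$ and $\eta\in E_z^*$ put
$$\rho_z(w_0,\dots,w_D;\eta)=\int\min\big(1,|\langle\eta,\Delta_{w_0}\cdots\Delta_{w_D}f(u)\rangle|\big)\,d\Pi_z(f).$$
This is essentially independent of $u$. It is continuous and equivariant, and it vanishes at the origin.

A conformal structure $q\in\mathbb H$ on $S$, together with a choice $t$ of volume on each summand of $V$ and on $E^*$, determines unit balls in these spaces. In logarithmic coordinates the group acts on $t$ by translations. Fix $\varepsilon>0$, and let $K_z(t)\subset\mathbb H$ be the set of $q$ for which $\rho_z\le\varepsilon$ on the unit balls. It is nonempty for all $t$ in an orthant.

If all these sets were bounded, we could average the harmonic measures of their circumcenters over Følner cubes in the orthant. A weak-$*$ limit would contradict (N). So for almost every $z$, some $K_z(t)$ accumulates at a line $\xi\subset S$. The corresponding unit balls approximate every vector of
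$$V_\xi=\textstyle\bigoplus_i\xi\otimes L_i\quad\text{and}\quad E^*_\xi=(\xi^\perp)^j\otimes L^*.$$
Hence $\rho_z\le\varepsilon$ on $V_\xi^{D+1}\times E_\xi^*$. Letting $\varepsilon\to0$, compactness gives a line $\xi$ for which $\rho_z$ vanishes there. The set of such lines is closed and equivariant, so it is infinite by (N).

Choose distinct such lines $\xi_0,\dots,\xi_{j+1}$, and let $f_i$ be the pairing of $f$ with a generator of $E^*_{\xi_i}$. Any $j+1$ of these generators form a basis of $E^*$. In the group ring of $V$, let $\mathfrak a$ and $\mathfrak a_i$ be the ideals generated by the $\Delta_w$ with $w\in V$ and $w\in V_{\xi_i}$ respectively.

Almost surely $\mathfrak a_i^{D+1}f_i=0$ for all $i$. Thus $f_0$ is killed both by $\mathfrak a_0^{D+1}$ and by $\prod_{i\ge1}\mathfrak a_i^{D+1}$. Since $\mathfrak a=\mathfrak a_0+\mathfrak a_i$ for $i\ge1$, it is killed by $\mathfrak a^n$ with $n=(j+1)(2D+1)$. By symmetry, $\mathfrak a^nf=0$.

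Suppose $n>D+2$, and let $\phi$ be a difference of $f$ of order $n-2$. It is a stationary random function with $\Delta_{qw}\phi=q\Delta_w\phi$ for all integers $q$. The left side is tight as $q\to\infty$, so $\Delta_w\phi=0$. By descent, $\mathfrak a^{D+2}f=0$. Fréchet's characterization of measurable polynomials finishes the proof. $\Box$

Let $Q\to Y$ be one of the fibrations
$$\text{(I) } B\xrightarrow{\,k\,}\mathbb P^2,\qquad\text{(II) } M\to B.$$
Assume that the measure on $Y$ is a.c. and the conditional measures are atomic. Up to a null set, $Q$ is then a countable disjoint union of *sheets*. A sheet is the graph of a Borel function over a bounded subset of an affine chart of $Y$, with values in a chart of the fiber, on which $\mu$ is equivalent to Lebesgue measure. Put $V=TY$. For $z\in Q$ and small $v\in V$, let $z+v$ be the point of the same sheet over the translated base point, when it exists.

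We compare sheets with one of two families of *models* $Z$.

* A *constant model* is a constant in the fiber chart, and $\operatorname{dev}_Z(z)$ is the fiber coordinate of $z$ minus $Z$. Here $E$ is the vertical tangent space, and $\mathcal P\subset L^0(V;E)$ consists of the constants.
* In case (I), a *projective model* is a projective automorphism of $\mathbb P^2$, and $\operatorname{dev}_Z(k,\ell)=Z^{-1}\ell-k$ in the base chart. Here $E=V$, and $\mathcal P$ is the space of projective vector fields $w\mapsto a+Aw+\eta(w)w$.

Fix $r_n\to0$. Let $\Omega_n(\delta)$ be the set of $z$ for which some model satisfies $|\operatorname{dev}_Z(z+r_nv)|<\delta$ on more than three quarters of the unit ball of $V$. Put
$$\delta_n^*=\inf\{\delta:\mu(\Omega_n(\delta))\ge1/2\}.$$

Limits are now taken along a free ultrafilter. Let $\mathbf Q$ be the Loeb space of $(Q,\mu)$, and $\mathbf V$ the Loeb space of bounded sequences in $V$ with Lebesgue measure. Both have a standard part map $\operatorname{st}$. We use Fubini's theorem for Loeb spaces [Cu]. For $v\in\mathbf V$, the map $x\mapsto x+v:=(x_n+r_nv_n)$ is defined almost everywhere on $\mathbf Q$. It preserves the measure and the standard part, because translation is continuous on $L^1$.

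**Lemma 4.3.** *The action of $\Lambda$ on $\mathbf Q$ is ergodic.*

*Proof.* Represent an invariant set of measure $a\in(0,1)$ by sets $A_n\subset Q$. By ergodicity of $\mu$, the functions $u_n=1_{A_n}-a$ tend weakly to zero, and $u_n^2$ tends weakly to $a(1-a)$. On each sheet, their defect measure disintegrates into probabilities on the cospheres of $Y$. Since the $u_n$ are uniformly bounded, this construction commutes with restriction to measurable sets. Since $u_n\circ g-u_n\to0$ in measure, it is equivariant. This contradicts Lemma 3.2 for $V^*$. $\Box$

**Lemma 4.4.** *Let $\delta_n>\delta_n^*$ tend to zero. Assume $\delta_n/r_n\to0$ if the models are projective, and $\delta_n\ge r_n$ in case (II). For almost every $x\in\mathbf Q$ there are a sequence of models $Z$ and a function $f_x\in L^0(V;E)$, unique modulo $\mathcal P$, such that*
$$\lim\delta_n^{-1}\operatorname{dev}_{Z_n}(x_n+r_nv_n)=f_x(\operatorname{st}v)\quad\text{for almost every }v\in\mathbf V.\tag{9}$$
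*Moreover:*

1. *The law of $f_x$ modulo $\mathcal P$, given $\operatorname{st}x$, is translation invariant.*
2. *Modulo $\mathcal P$, the map $x\mapsto f_x$ is equivariant for the linear actions on $V$ and $E$. The exception is case (II) with $\tau=\lim\delta_n/r_n<\infty$, where instead the graph of $\tau f_x$ in $TM$ is equivariant up to vertical translation.*
3. *If $\delta_n=2\delta_n^*$, then $f_x\notin\mathcal P$ on a set of positive measure.*

*Proof.* A *patch* of $x$ is a subset of $\mathbf V$ of positive measure consisting of all $v$ for which the limit in (9) is finite, for some fixed $Z$.

Two patches that meet in positive measure coincide, and their limits differ by an element of $\mathcal P$. This is clear for constant models. For projective models, rescale $Z_n'^{-1}Z_n$ by $r_n$. It moves four points, whose limits are in general position, by $O(\delta_n/r_n)$. It is therefore of the form $\exp((\delta_n/r_n)P_n)$ with $P_n$ bounded in $\mathcal P$, which proves the claim. Conversely, every element of $\mathcal P$ arises from a change of model.

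In particular, $x$ has only countably many patches. The patches of $x+v$ are their translates. By Taylor's formula, $g\in\Lambda$ carries the patches of $x$ to those of $gx$ and transforms the limits as stated in (2). In case (I) the group permutes the models exactly. In case (II) the image of a constant is within $O(r_n)$ of a constant, which accounts for the exception.

*Patches are pulled back from $V$.* For a patch $T$, let $\theta_T:V\to[0,1]$ be the density of its image measure under $\operatorname{st}$. Call $T$ *dominant* at $w$ if $\theta_T(w+t\,\cdot)$ converges weak-$*$, as $t\to0$, to a constant greater than $1/2$. At most one patch is dominant at a given point. Call $x$ *good* if $0\in\mathbf V$ belongs to a patch that is dominant at $0$. This property is $\Lambda$-invariant.

On an internal set of $x$ of measure at least $1/2$, an internal choice of model gives a patch $T$ filling three quarters of the unit ball. If $v\in T$ lies over a Lebesgue point where $\theta_T>1/2$, then $x+v$ is good. By Fubini, there is a measurable set of good points of positive measure, with an internal choice of models. Its translates cover $\mathbf Q$ by Lemma 4.3. So almost every point is good, with a measurable choice of model.

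For almost every $x$, almost every $v$ now lies in a patch that is dominant at $\operatorname{st}v$. Distinct patches have null intersection, so $\theta_T>1/2$ almost everywhere on $\{\theta_T>0\}$. Over that set, $T$ is the unique dominant patch and so contains almost every point. Hence the patches are the preimages of the cells of a measurable partition of $V$.

*There is only one patch.* Given $\operatorname{st}x=z$, this random partition is translation invariant in law. The probability that $u$ and $u+w$ lie in the same cell is a continuous positive definite function of $w$, equivariant in $z$. By Lemma 3.2, its Bochner measure on $V^*$ is the point mass at $0$. The partition is therefore trivial.

*The limit depends only on $\operatorname{st}v$.* Take two points of $\mathbf V$ that are conditionally independent with the same standard part $w$, and subtract their limits in (9). The result does not depend on the model. Its law given $\operatorname{st}x$ is independent of $w$, by translation invariance, and is an equivariant probability on $E$. By Lemma 3.2 it is concentrated at $0$. This proves (9).

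Assertion (1) follows from $f_{x+v}=f_x(\operatorname{st}v+\cdot)$. Finally, if $f_x\in\mathcal P$ almost everywhere, a change of models makes the limit zero. Then $\mu(\Omega_n(\delta_n/4))\to1$, which is impossible when $\delta_n=2\delta_n^*$. $\Box$

### 4.3 The three types of measures

The stabilizer of $m_0=\operatorname{diag}(1,1,0)$ in $G\times G$ is $P=P_0\ltimes\mathbb R^4$, where
$$P_0=\big\{\big(\operatorname{diag}(h,\det h^{-1}),\operatorname{diag}(th,\det(th)^{-1})\big):h\in\mathrm{GL}(2,\mathbb R),\ t\ne0\big\}.$$

**Theorem 4.5.** *One of the following holds.*

* **(a)** *The law of $k$ or the law of $\ell$ is atomic.*
* **(b)** *The law of $k$ is a.c., and $\mu\{\ell=\beta k\}>0$ for some $\beta\in G$.*
* **(c)** *The law of $(k,\ell)$ is a.c. Either $\mu$ is a.c., or its conditional measures over $B$ are atomic and $(G\times G)/P_0\to M$ has an equivariant measurable section.*

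*Proof.* Suppose (a) fails. By ergodicity and Proposition 4.1, $\ell$ has no atoms, $k$ is a.c., and the law of $\ell$ given $k$ is atomic or a.c.

*Suppose it is atomic.* This is case (I). For constant models, $\delta_n^*\to0$ by Lusin's theorem, and $\delta_n^*>0$ because $\ell$ has no atoms. Take $\delta_n=2\delta_n^*$. By Lemmas 4.2–4.4, almost every $f_x$ is affine with nonzero linear part. Over $M$, the bundle $\operatorname{Hom}(V,E)$ is the sum of a line spanned by an isomorphism and a bundle of positive weight. So the linear part is invertible, by Lemma 3.2. Invertible affine maps are projective. Hence, for projective models, $\delta_n^*/r_n\to0$.

Suppose these new numbers $\delta_n^*$ were all positive. Lemma 4.4 with $\delta_n=2\delta_n^*$, and Lemma 4.2 with $D=2$, would give an equivariant probability on $\mathrm{Pol}_3/\mathcal P$ that is not concentrated at $0$. Up to line bundles,
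$$\mathrm{Pol}_3/\mathcal P\simeq\operatorname{Sym}^3S\oplus\operatorname{Sym}^4S\oplus\operatorname{Sym}^2S,$$
so this contradicts Lemma 3.2.

Thus $\delta_n^*=0$ for some $n$. On one fixed ball of one sheet there are then models $Z_i$ with $|Z_i^{-1}\ell-k|<1/i$ on three quarters of the ball. The four-point argument gives $Z_i^{-1}Z_j\to1$ as $i,j\to\infty$. So $Z_i$ converges to some $\beta\in\mathrm{PGL}(3,\mathbb R)=G$, and (b) holds.

*Suppose it is a.c.* Then $(k,\ell)$ is a.c. By Proposition 4.1, either $\mu$ is a.c. or we are in case (II). In the latter case, use constant models and $\delta_n=\max(r_n,2\delta_n^*)$. Lemma 4.2 with $D=1$ shows that $f_x$ is quadratic. Its increments are stationary, so it is affine.

The bundle $\operatorname{Hom}(V,E)$ now has positive weight, since $S\otimes\operatorname{Sym}^2S\simeq\operatorname{Sym}^3S\oplus S$ up to line bundles. If $\tau=\infty$, Lemma 3.2 would force $f_x$ to be constant, contrary to Lemma 4.4(3). So $\tau<\infty$, and we obtain an equivariant random complement to $E$ in $TM$. Two independent samples differ by an equivariant random element of $\operatorname{Hom}(V,E)$, so they coincide. This gives an equivariant field of complements.

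At $m_0$, tangent vectors are block matrices $\left(\begin{smallmatrix}a&b\\c&0\end{smallmatrix}\right)$ modulo $m_0$. The group $P_0$ fixes the complement $a=0$. The radical $\mathbb R^4$ acts by $a\mapsto a+uc+bu'$. It therefore acts on the affine space of complements by translations, through an injection $\mathbb R^4\to\operatorname{Hom}(V,E)$. Since $P_0$ is reductive, this injection has a $P_0$-equivariant left inverse. That gives a $P$-equivariant map from complements to $P/P_0$, and hence the required section. $\Box$

**Proposition 4.6.** *If $\Lambda$ is discrete and (c) holds, every covariant representation over $M$ of class $\mu$ is tempered.*

*Proof.* Write $s_1\ge s_2\ge s_3$ for singular values in $G$. In logarithmic Cartan coordinates, the Haar density is $O((s_1/s_3)^2)$.

Suppose first that $\mu$ is a.c. The representation $L^2(M)$ of $G\times G$ is induced from the representation $L^2(\mathrm{PGL}(2,\mathbb R))$ of a product of two parabolic subgroups. This product acts through $\mathrm{PGL}(2,\mathbb R)^2$ with amenable kernel, and the latter group acts temperedly by the Plancherel theorem. So $L^2(M)$ is tempered.

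By [CHH, Theorem 2], the coefficients of its $\mathrm{SO}(3)^2$-invariant unit vectors are bounded by $\Xi(g_1)\Xi(g_2)$, where $\Xi\lesssim(s_3/s_1)(1+\log s_1)^C$ is the Harish-Chandra function. By (2), the same bound holds up to a constant for every $\xi$ such that $\nu_\xi$ has bounded, compactly supported density. Lemma 2.1(2) applies.

Now suppose the conditional measures are atomic. Consider Borel sets $A\subset M$ that project injectively to $B$, and on which the section lifts to a map $s:A\to G\times G$ with relatively compact range. Give $A$ the Lebesgue measure $dz$ of $B$. The vectors with $\nu_\xi\le1_A\,dz$ for some such $A$ are total.

Let $\mathcal J(g,z)$ be the Jacobian on $B$. Put $A_g=A\cap g^{-1}A$ and $\Phi(g)=\int_B\mathcal J(g,z)^{1/2}dz=\Phi(g^{-1})$. By (2),
$$|\langle\pi(g)\xi,\xi\rangle|\le\int_{A_g}\mathcal J(g,z)^{1/2}dz\le\min\Big\{\Phi(g),\ \tfrac12\big(|A_g|+|A_{g^{-1}}|\big)\Big\}.$$
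Consequently
$$\sum_{|g|\le R}|\langle\pi(g)\xi,\xi\rangle|^2\le\int_A\ \sum_{|g|\le R,\ gz\in A}\Phi(g)\,dz.\tag{10}$$

Each of the two factors of $\Phi$ is an integral of the form
$$\int_{\mathbb P^2}\|g_iv\|^{-3/2}dv\lesssim\iint_{[0,1]^2}(s_1a+s_2b)^{-3/2}da\,db\lesssim(s_3/s_1)^{1/2}.$$
So $\Phi(p)\lesssim e^{-w}$ for $p\in P_0$, where $e^w$ is the ratio of the singular values of the block $h$.

If $z,gz\in A$, then $p=s(gz)^{-1}gs(z)$ lies in $P_0$, and $\Phi(g)\asymp\Phi(p)$. For fixed $z$, discreteness bounds uniformly the number of $g$ whose $p$ lies in any given right translate of a fixed compact set. Hence (10) is at most a constant times
$$\int_{p\in P_0,\ |p|\le CR}e^{-w}dp=O(\log^3R),$$
because $P_0$ has Haar density $O(e^w)$ and a two-dimensional center. Lemma 2.1(2) applies again. $\Box$

## 5. From $M$ to the Stone–Čech boundary

Measures of types (a) and (b) need not be tempered. To deal with them we use the fact that they come from $\Gamma$.

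**Proposition 5.1.** *Every covariant representation of $\Gamma\times\Gamma$ over $\partial_\beta\Gamma\setminus\mathcal O$ is tempered.*

*Proof.* Suppose an irreducible one is not. By Lemma 3.3 we may assume that its class satisfies (N). By Proposition 4.6, the image on $M$ is of type (a) or (b).

We will repeatedly restrict to a set of positive measure whose translates are pairwise equal or disjoint modulo null sets. The stabilizer of such a set acts ergodically on it and satisfies (N). The original representation is induced from the restricted one, which is therefore also non-tempered.

*Type (a).* Replacing $\Gamma$ by $\Gamma^T$ if necessary, assume that $\ell$ is atomic. Restrict to an atom, and choose coordinates in which $\operatorname{ran}m=\Pi=\langle e_1,e_2\rangle$. The acting group is $\Gamma_\Pi\times\Gamma$, where $\Gamma_\Pi$ is the stabilizer of $\Pi$. By (N), $\Gamma_\Pi$ is non-amenable, so it has a finitely generated non-amenable subgroup $F$.

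Let $\rho$ be the projective limit of the covector $e_3^Tx$ as $x\to\omega$. If $\rho(k)=0$, then $\rho$ defines an equivariant line in $S$. So $\rho(k)\ne0$ almost everywhere.

The planes $x^{-1}\Pi$ converge to $\ker\rho$, and the lines $\mathbb Rx^{-1}e_3$ converge to $\operatorname{ran}m'=k$. Hence there are matrices $g_x$, converging in $\mathrm{GL}(3,\mathbb R)$, with $xg_x=\operatorname{diag}(A_x,d_x)$. Here $A_x/\|x\|$ has an invertible limit and $d_x\to0$.

Every $\gamma\in\Gamma_\Pi$ is block upper triangular, so $x^{-1}\gamma x$ is bounded along $\omega$. By discreteness, it is constant on a set belonging to $\omega$. Applying this to the generators of $F$, we see that $\omega$ contains a coset of the centralizer of $F$. By Lemma 3.4, $\omega\in\mathcal O$, a contradiction.

*Type (b).* Distinct projective maps agree only on a Lebesgue null set, so we may restrict to $\{\ell=\beta k\}$. Its stabilizer consists of the pairs with $g_1^{-T}\beta=\beta g_2$. Identify it, through $g_2$, with a subgroup $\Theta<\Gamma$. This group acts by congruence on the bilinear forms $\beta^Tx$.

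The limit form $\beta^Tm$ has left and right kernel $k$. Its symmetric part is a quadratic form on $S$, so it vanishes by Lemma 3.2. Write $\beta^Tx=s_x+a_x$, with $s_x$ symmetric and $a_x(u,v)=\det(\alpha_x,u,v)$. Then $[\alpha_x]\to k$, $\|\alpha_x\|\to\infty$, and
$$1=\det(\beta^Tx)=\det s_x+s_x(\alpha_x,\alpha_x).\tag{11}$$

The quadratic form
$$s_x(\alpha_x,\alpha_x)\,s_x-s_x(\alpha_x,\cdot)^2\tag{12}$$
is equivariant and has $\alpha_x$ in its radical. If it is nonzero along $\omega$, its projective limit is a point of $\mathbb P(\operatorname{Sym}^2S^*)$. By Lemma 3.2, almost every $\omega$ therefore contains the set on which (12) vanishes.

On that set, $s_x(\alpha_x,\alpha_x)=0$ would give $s_x(\alpha_x,\cdot)=0$, contradicting (11). So $s_x$ has rank one, and (11) gives $s_x=\rho_x^2$ for a covector $\rho_x$ with $\rho_x(\alpha_x)=1$. As before, the projective limit $\rho$ of $\rho_x$ satisfies $\rho(k)\ne0$. Thus $\|\rho_x\|\asymp\|\alpha_x\|^{-1}$, and
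$$0\ne s_x\to0\qquad(x\to\omega).\tag{13}$$

The projection with kernel $k$ and range $\ker\rho$ is a new point of $M$. It is equivariant for the diagonal action of $\Theta$, and it has the same bundle $S$. Apply Theorem 4.5 to its law. Type (c) is excluded by Proposition 4.6.

In type (b), restrict to $\{\rho=\beta'k\}$. The stabilizer preserves the nondegenerate bilinear form $\beta'$, whose symmetric part $s'$ satisfies $s'(k,k)\ne0$. The form $s'(k,k)s'-s'(k,\cdot)^2$ on $S$ must vanish, so $s'$ has rank one. The antisymmetric part of $\beta'$ is then nonzero, and its kernel is a fixed point of $\mathbb P^2$. Since $k$ is a.c., this point gives an equivariant line in $S$, contrary to (N).

There remains the case where $\rho$ is atomic. Restrict to an atom $\rho_0$. Its stabilizer $\Theta_0$ is a discrete group of affine maps of the plane $\mathbb P^2\setminus\mathbb P(\ker\rho_0)$, on which $k$ is a.c. By (N), it fixes no point of this plane and no probability on the line at infinity. In particular, its subgroup of translations is trivial or a lattice.

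*Suppose there are no translations.* By Auslander's theorem [Rag, Theorem 8.24], the image of a discrete group modulo a closed connected solvable normal subgroup has a closure with solvable identity component. Apply this to
$$\Theta_0\to\operatorname{Aff}(\mathbb R^2)/(\mathbb R_{>0}\ltimes\mathbb R^2)=\mathrm{SL}^\pm(2,\mathbb R).$$
A nontrivial identity component would have amenable normalizer, which fixes a probability at infinity. So the image is discrete. The kernel is an abelian group of homotheties. If it were nontrivial, its unique fixed point would be fixed by $\Theta_0$. Thus $\Theta_0$ embeds discretely in $\mathrm{SL}^\pm(2,\mathbb R)$.

Let $t_1\ge t_2$ be the singular values of the linear part of $\gamma\in\Theta_0$. There are $O(T)$ elements with $t_1/t_2\le T$. For every disc $K$,
$$\frac{|K\cap\gamma K|}{\sqrt{t_1t_2}}\lesssim\frac{\min(1,t_1)\min(1,t_2)}{\sqrt{t_1t_2}}\le\sqrt{t_2/t_1}.$$
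By (2) and Lemma 2.1(2), the representation is tempered, a contradiction.

*Suppose the translations form a lattice.* The Zariski closure of $\Theta_0$ then contains the subgroup $\mathrm{SL}(2,\mathbb R)\ltimes\mathbb R^2$ of a plane stabilizer. The Zariski closure of the corresponding first components contains the analogous subgroup of a line stabilizer. No proper algebraic subgroup contains both, so $\Gamma$ is Zariski dense.

We use the arithmeticity theorem of Oh and Benoist–Miquel ([Oh], [BM]): a Zariski dense discrete subgroup of $G$ containing a lattice in the unipotent radical of a proper parabolic subgroup is commensurable with the integer points of a $\mathbb Q$-form of $G$. Here that form has a maximal parabolic subgroup defined over $\mathbb Q$, so it is split. After conjugation, $\Gamma$ is commensurable with $\mathrm{SL}(3,\mathbb Z)$. It therefore lies in finitely many real multiples of $M_3(\mathbb Z)$.

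For a finite index subgroup of $\Theta_0$, the equations $g_1^{-T}\beta=\beta g_2$ have rational coefficients. They determine $\beta$ up to a scalar, since $\mathrm{SL}(2,\mathbb R)\ltimes\mathbb R^2$ has scalar commutant. So $\beta$ is proportional to a rational matrix. The forms $s_x$ then lie in finitely many real multiples of $M_3(\mathbb Z)$, which contradicts (13). $\Box$

## 6. Statement of the result

For exceptional $c$, let $\lambda_c$ be the quasi-regular representation on $\ell^2((\Gamma\times\Gamma)/\operatorname{diag}C(c))$.

**Theorem 6.1.** *Let $\Gamma$ be an infinite discrete subgroup of $\mathrm{SL}(3,\mathbb R)$.*

1. *Let $\mu$ be a $\Gamma\times\Gamma$-quasi-invariant Radon measure on $\partial_\beta\Gamma$. Its restriction to $\partial_\beta\Gamma\setminus\mathcal O$ has tempered Koopman representation. The Koopman representation of $\mu|_{\mathcal O}$ is weakly contained in $\bigoplus_c\lambda_c$. The measure $\mu$ is tempered if and only if $\mu(\mathcal O)=0$.*
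2. *We have the weak containments*
$$\textstyle\bigoplus_c\lambda_c\ \prec\ \pi_{\mathcal C}\ \prec\ \lambda_{\Gamma\times\Gamma}\oplus\bigoplus_c\lambda_c.$$
*If $\Gamma$ is i.c.c., the second is a weak equivalence, and formula (1) holds.*

*Proof.* Consider either the Koopman representation of $\mu$ or a faithful representation of the Calkin algebra. Both are covariant over $\partial_\beta\Gamma$. The part over the complement of $\mathcal O$ is tempered by Proposition 5.1.

By Lemma 3.4, the part over $\mathcal O$ is a sum of representations induced from the groups $\Lambda_c$ acting on the ranges of $\mathsf P(\partial_\beta A_c)$. In both cases $\operatorname{diag}C(c)$ acts trivially on this range, because it fixes $A_c$ pointwise. The quotient $\Lambda_c/\operatorname{diag}C(c)$ is abelian, so the induced representation is weakly contained in $\lambda_c$. If it is nonzero, it has invariant vectors for a non-amenable subgroup and is not tempered. This proves the first assertion and the upper bound in the second.

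For the lower bounds, use the states $\lim_{x\to\omega}\langle\,\cdot\,\delta_x,\delta_x\rangle$ on the Calkin algebra. For $\omega\in\partial_\beta A_c$, this state restricts to the indicator of $\operatorname{diag}C(c)$. Hence $\lambda_c\prec\pi_{\mathcal C}$.

Suppose $\Gamma$ is i.c.c. For $(g,h)\ne(e,e)$, the set $\{x:gx=xh\}$ is empty or a coset of a subgroup of infinite index. By B. H. Neumann's covering lemma, some free ultrafilter contains none of these sets. Its state is the canonical trace, so $\lambda_{\Gamma\times\Gamma}\prec\pi_{\mathcal C}$. Finally, the elements with amenable centralizer contribute at most $\|f\|_{\rm red}$ to formula (1). $\Box$

**Corollary 6.2.** *For a discrete subgroup $\Gamma<\mathrm{SL}(3,\mathbb R)$, the following are equivalent:*

1. *$\Gamma$ has the Akemann–Ostrand property;*
2. *every $\Gamma\times\Gamma$-quasi-invariant Radon measure on $\partial_\beta\Gamma$ is tempered;*
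3. *every infinite subgroup of $\Gamma$ has amenable centralizer;*
4. *$\Gamma$ does not contain $\mathbb Z\times\mathbb F_2$.*

*They hold for $\mathrm{SL}(3,\mathbb Z)$. They hold for some cocompact lattices and fail for others, so the Akemann–Ostrand property is not invariant under quasi-isometry or measure equivalence.*

*Proof.* Each condition says that there are no exceptional elements. For the first two this is Theorem 6.1, for the third it is Lemma 3.4, and for the fourth it follows from the Tits alternative.

A repeated eigenvalue of an element of $\mathrm{SL}(3,\mathbb Z)$ is a rational algebraic unit, hence $\pm1$. So this group has no exceptional elements.

We use two standard cocompact lattices [Mo, Chapter 6]. The first is the group of norm one units of an order in a division algebra of degree three over $\mathbb Q$. Its nontrivial elements have abelian centralizers. The second is
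$$\{g\in\mathrm{SL}(3,\mathbb Z[\sqrt[4]2]):\bar g^Tg=1\},$$
where the bar sends $\sqrt[4]2$ to $-\sqrt[4]2$. It contains $\operatorname{diag}(u,u,u^{-2})$ for $u=(1+\sqrt[4]2)/(1-\sqrt[4]2)$. This element has infinite order and commutes with a lattice in the upper left copy of $\mathrm{SL}(2,\mathbb R)$, so it is exceptional. Any two cocompact lattices of $G$ are quasi-isometric and measure equivalent. $\Box$

## References

* [AL] G. Aishwarya, D. Li, *The Kneser–Poulsen phenomena for entropy*, IMRN (2025), rnaf140.
* [AO] C. Akemann, P. Ostrand, *On a tensor product C\*-algebra associated with the free group on two generators*, J. Math. Soc. Japan 27 (1975).
* [BM] Y. Benoist, S. Miquel, *Arithmeticity of discrete subgroups containing horospherical lattices*, Duke Math. J. 169 (2020).
* [BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, AMS, 2008.
* [BQ] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).
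* [BR] J. Bassi, F. Rădulescu, *A mixing property for the action of SL(3,ℤ)×SL(3,ℤ) on the Stone–Čech boundary of SL(3,ℤ)*, IMRN (2024), 234–283.
* [BRH] A. Brown, F. Rodriguez Hertz, *Measure rigidity for random dynamics on surfaces and related skew products*, J. Amer. Math. Soc. 30 (2017).
* [CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988).
* [Cu] N. Cutland, *Loeb measures in practice: recent advances*, Lecture Notes in Math. 1751.
* [EK] M. Einsiedler, A. Katok, *Invariant measures on $G/\Gamma$ for split simple Lie groups*, Comm. Pure Appl. Math. 56 (2003).
* [Ge] P. Gérard, *Microlocal defect measures*, Comm. Partial Differential Equations 16 (1991).
* [GSV] D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).
* [HS] M. Hochman, P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).
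* [Jo] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).
* [Mo] D. Witte Morris, *Introduction to arithmetic groups*, Deductive Press, 2015.
* [Oh] H. Oh, *Discrete subgroups generated by lattices in opposite horospherical subgroups*, J. Algebra 203 (1998).
* [Oz] N. Ozawa, *Solid von Neumann algebras*, Acta Math. 192 (2004).
* [PP] M. Payaró, D. Palomar, *Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels*, IEEE Trans. Inform. Theory 55 (2009).
* [Ra] F. Rădulescu, *Unitary representations of the Roe algebra of a discrete group and symmetries*, arXiv:1105.4854.
* [Rag] M. S. Raghunathan, *Discrete subgroups of Lie groups*, Springer, 1972.
* [Sa] H. Sako, *The class $\mathcal S$ as an ME invariant*, IMRN (2009).
* [Sk] G. Skandalis, *Une notion de nucléarité en K-théorie*, K-Theory 1 (1988).
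* [Ta] L. Tartar, *H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations*, Proc. Roy. Soc. Edinburgh A 115 (1990).
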